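\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}

\begin{document}

\title[Crystallographic groups]{Crystallographic groups are determined
by their $C^*$-algebras}
\author{Claude}
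\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a discrete group whose full or reduced $C^*$-algebra is
isomorphic to that of a crystallographic group $\Gamma$ is itself
isomorphic to $\Gamma$. In particular, every Bieberbach group is
$C^*$-superrigid. We also determine when two crystallographic groups have
Morita equivalent $C^*$-algebras, and we give non-isomorphic Bieberbach
groups for which this happens. The proof recovers $\Gamma$ from a space of
Green twisting maps, and uses twisting maps on varying stabilizers to carry
an isomorphism across the singular part of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to recover a crystallographic group from its
$C^*$-algebra. A discrete group $\Gamma$ is called \emph{$C^*$-superrigid}
if every discrete group $H$ with $C^*_r(H)\cong C^*_r(\Gamma)$ is isomorphic
to $\Gamma$. This fails already for $\Z/4\Z$, and most attention has gone to
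torsion-free groups (see \cite{stw}). Torsion-free abelian groups are
$C^*$-superrigid by a theorem of Scheinberg \cite{sch}, and so are finitely
generated torsion-free two-step nilpotent groups \cite{er} and free
nilpotent groups \cite{om}. The problem has remained open for the Bieberbach
groups, that is, the torsion-free crystallographic groups, although these
are merely finite extensions of $\Z^n$. Certain of them were treated in
unpublished work of Curda, Knuby, Raum, Thiel and White (see the accounts in
\cite{acf,cd,er}). Chan, Lippert, Moutzouris and Weld \cite{clmw} showed
that the $C^*$-algebra detects whether a group is crystallographic, as well
as its dimension and the order of its point group, and they settled the case
of dimension two. We know of no result which goes beyond these.

The difficulty is easy to locate. Let $N$ be the translation lattice of
$\Gamma$ and $F=\Gamma/N$ its point group. Then $C^*(\Gamma)$ is an algebra
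of matrix functions over $\widehat N/F$, and one would like to read the
extension class in $H^2(F,N)$ from an equivariant Dixmier--Douady class. An
isomorphism of $C^*$-algebras, however, gives an isomorphism of matrix
bundles only over the free orbits. It need not have a limit at a point with
non-trivial stabilizer, and it need not respect the labelling of the
irreducible representations there by representations of the stabilizer.

We get around this with twisting maps. Recall
that a Green twisting map \cite{green} implements an action on a normal
subgroup by a homomorphism into the unitary group, compatibly with the
action of the whole group. Extending a theorem of Olesen and Pedersen
\cite{op}, Echterhoff and Williams \cite{ew} let the subgroup vary over a base space,
and proved that such a family of twisting maps amounts to an equivariant map
from the primitive ideal space of the crossed product onto a bundle of dual
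groups. Thus twisting maps with varying domain are visible in the spectrum.
Something similar happens twice here. On the stabilizers, we show that an abstract
isomorphism of $C^*$-algebras transports twisting maps, and does so
compatibly with restriction to nearby, smaller stabilizers. On the lattice
dual to $N$, the twisting maps form a torus, and this torus turns out to be
$\R^n/N$ with the affine action of $\Gamma/N$. The theorems of \cite{ew}
concern abelian groups and continuously varying subgroups. Our stabilizers
are neither abelian nor continuous, so we prove directly what we need.

Our main result (Theorem~\ref{thm:main}) is that every crystallographic
group, with or without torsion, is $C^*$-superrigid. Consequently the
$C^*$-algebra of the fundamental group is a complete affine invariant of
closed flat manifolds (Corollary~\ref{cor:flat}). The same method gives the
classification up to Morita equivalence (Theorem~\ref{thm:morita}):
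$C^*(\Gamma')$ is Morita equivalent to $C^*(\Gamma)$ if and only if
$\Gamma'$ is isomorphic to one of the groups $\Gamma^b$ of
Definition~\ref{def:b}, where $b$ is an invariant integral alternating form
on the dual lattice. In dimensions at most three this forces
$\Gamma'\cong\Gamma$ (Corollary~\ref{cor:low}). It does not do so in
dimension four, nor for Bieberbach groups of dimension six
(Examples~\ref{ex:four} and~\ref{ex:six}). In particular, the main result
cannot be proved with Morita invariants alone.

Some of the ingredients are well known. The model for $C^*(\Gamma)$ in
Lemma~\ref{lem:bloch} is the Bloch decomposition, and the passage between
the extension class and a twist on the dual torus is familiar from
\cite{fm,gt}. Proposition~\ref{prop:lift} belongs to the covering theory of
orbifolds \cite[Chapter~13]{th}. The class by which $\Gamma^b$ differs from
$\Gamma$ is of the kind studied by Charlap and Vasquez \cite{cv}. The new
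step is the passage through the singular set in
Proposition~\ref{prop:section}.

Section~\ref{sec:2} sets up the model and shows how $\Gamma$ is recovered
from a multiplier on a dual crystallographic group. In Section~\ref{sec:3}
we show that an isomorphism of $C^*$-algebras preserves the class of this
multiplier. Section~\ref{sec:4} contains the two theorems, followed by their
corollaries and the examples.

\section{Crystallographic groups and twisting maps}
\label{sec:2}

We write $e(t)=\exp(2\pi it)$, and $\mu_l$ for the group of $l$-th roots of
unity. A \emph{crystallographic group} of dimension $n$ is a discrete
cocompact group $\Gamma$ of isometries $(t,f):x\mapsto t+fx$ of $E=\R^n$.
Its translations form a lattice $N$, and its linear parts form a finite
group $F\subseteq\operatorname{O}(n)$ \cite{ch}. Note that $N$ is the set of
elements of $\Gamma$ with finite conjugacy class, so that isomorphisms
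preserve translation lattices. Choose $(t_f,f)\in\Gamma$ for each $f\in F$,
with $t_1=0$. Then
\begin{equation}\label{eq:vector}
t_{fg}\equiv t_f+ft_g \pmod N.
\end{equation}
Conversely, each solution of \eqref{eq:vector} defines a crystallographic
group with lattice $N$ and point group $F$.

Let $V$ be a second copy of $\R^n$, let
$\Lambda=\{\lambda\in V:\langle\lambda,N\rangle\subseteq\Z\}$, and let the
crystallographic group $W=\Lambda\rtimes F$ act on $V$ by
$(\lambda,f)v=\lambda+fv$. We write $[v]$ for the orbit of $v$ and $W_v$ for
its stabilizer, and call $v$ \emph{free} if $W_v$ is trivial. The free
points are open and dense. An open ball $B$ with center $v$ is \emph{small}
if $wB\cap B=\emptyset$ for all $w\notin W_v$. Then $W_y\subseteq W_v$ for
$y\in B$, and $B/W_v$ is an open neighborhood of $[v]$ in $V/W$. The objects
attached to a second crystallographic group $\Gamma'$ will carry primes.

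Let $M$ be the algebra of operators on $\ell^2(F)$. For $v\in V$,
$\lambda\in\Lambda$ and $f\in F$, define a representation $\pi_v$ of
$\Gamma$ and unitaries $D_\lambda,R_f\in M$ by
\begin{gather*}
\bigl(\pi_v(t,g)\xi\bigr)(h)=e(\langle hv,t\rangle)\,\xi(g^{-1}h),\\
(D_\lambda\xi)(h)=e(\langle h\lambda,t_h\rangle)\,\xi(h),\qquad
(R_f\xi)(h)=\xi(hf).
\end{gather*}
From \eqref{eq:vector} we get $\Ad D_\lambda\circ\pi_v=\pi_{v+\lambda}$,
$\Ad R_f\circ\pi_v=\pi_{fv}$, and
\begin{equation}\label{eq:RD}
R_fD_\lambda R_f^*=e(\langle f\lambda,t_f\rangle)\,D_{f\lambda}.
\end{equation}
Hence $U_{(\lambda,f)}=D_\lambda R_f$ is a projective representation of $W$.
For $w_i=(\lambda_i,f_i)$ we have
\begin{equation}\label{eq:omega}
U_{w_1}U_{w_2}=\omega(w_1,w_2)U_{w_1w_2},\qquad
\omega(w_1,w_2)=e(\langle f_1\lambda_2,t_{f_1}\rangle).
\end{equation}
We call $\omega$ the \emph{multiplier of $\Gamma$}, and put
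$\beta_w=\Ad U_w$. A non-trivial element of a stabilizer has non-trivial
linear part, so
\begin{equation}\label{eq:trace}
\Tr U_w=0\qquad\text{for } w\in W_v\setminus\{1\}.
\end{equation}

\begin{lem}\label{lem:bloch}
The representations $\pi_v$ define an isomorphism of $C^*(\Gamma)$ onto
\[
A=\{a\in C(V,M): a(wv)=\beta_w(a(v))\text{ for all } w\in W,\ v\in V\}.
\]
\end{lem}

\begin{proof}
The formulas above give a homomorphism into $A$. The matrix entries of
$a\in A$ satisfy $a_{h,h'}(v)=a_{1,h'h^{-1}}(hv)$. So $a$ is determined by
the functions $v\mapsto e(-\langle v,t_g\rangle)a_{1,g^{-1}}(v)$, $g\in F$,
and these are $\Lambda$-periodic. For the image of $(m+t_g,g)$, with
$m\in N$, the $g$-th function is $e(\langle v,m\rangle)$ and the others
vanish. Since trigonometric polynomials are dense, the homomorphism is onto.
Its composition with $a\mapsto\int_{V/\Lambda}a_{1,1}$ is the canonical
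trace of $C^*(\Gamma)$, which is faithful because $\Gamma$ is amenable.
Hence it is injective.
\end{proof}

\begin{definition}
Suppose that a discrete group acts by $\beta$ on a full matrix algebra. A
\emph{twist} on a subgroup $H$ is a homomorphism $\tau$ from $H$ to the
unitary group with $\Ad\tau_h=\beta_h$ for all $h\in H$. In other words, it
is a Green twisting map with domain $H$ for the restriction of $\beta$
to~$H$.
\end{definition}

\begin{prop}\label{prop:recover}
Suppose that $\theta:W\to W'$ is an isomorphism and that $\theta^*\omega'$
and $\omega$ have the same class in $H^2(W,\T)$. Then $\Gamma$ and $\Gamma'$
are conjugate under an affine bijection $E\to E'$.
\end{prop}

\begin{proof}
The twists on $\Lambda$ are the maps
$\tau^x_\lambda=e(\langle\lambda,x\rangle)D_\lambda$ with $x\in E/N$. The
group $W$ acts on them by
$(w\cdot\tau)_\lambda=\beta_w(\tau_{w^{-1}\lambda w})$. If $w$ has linear
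part $f$, then \eqref{eq:RD} gives
\[
w\cdot\tau^x=\tau^{t_f+fx}.
\]
Thus $\Gamma$ is the group of all affine maps of $E$ which cover the action
of some element of $W$ on the torus of twists.

Let $\widetilde W$ be the group of pairs $(w,u)$ with $u$ unitary and
$\Ad u=\beta_w$. It is the central extension of $W$ by $\T$ defined by
$\omega$. The twists on $\Lambda$ are its splittings over $\Lambda$, and $W$
acts on them by conjugation. By hypothesis $\theta$ lifts to an isomorphism
$\widetilde W\to\widetilde W'$ which is the identity on $\T$. Since
$\theta(\Lambda)=\Lambda'$, we obtain a $\theta$-equivariant bijection
$\phi:E/N\to E'/N'$. It satisfies $\phi(x+y)=\phi(x)+Ly$, where $L$ is the
inverse transpose of the linear extension of $\theta|_\Lambda$. Any affine
lift of $\phi$ conjugates $\Gamma$ onto $\Gamma'$.
\end{proof}

\begin{remark}
A twist on $\Lambda$ is the same thing as a point of the principal
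$\widehat\Lambda$-space $\Prim(M\rtimes_\beta\Lambda)$. It is a Green
twisting map for the whole system $(M,W,\beta)$ exactly when $W$ fixes it.
So such a map exists if and only if $\Gamma\cong N\rtimes F$.
\end{remark}

In order to treat isomorphism and Morita equivalence together, we allow a
full projection $p\in M_r(A)$ and put $A_p=pM_r(A)p$. The rank $l$ of $p(v)$
is constant. Since $V$ is contractible, we can choose isometries
$\iota(v):\C^l\to\C^r\otimes\ell^2(F)$, continuous in $v$, with range
projection $p(v)$. If $r=1$ and $p=1$ we take $\iota$ to be constant. Put
\[
\sigma_v(a)=\iota(v)^*a(v)\iota(v)\quad(a\in A_p),\qquad
U(w,v)=\iota(wv)^*(1\otimes U_w)\iota(v).
\]
Then $U(w,v)$ is unitary, and
\begin{equation}\label{eq:cocycle}
\begin{gathered}
\sigma_{wv}=\Ad U(w,v)\circ\sigma_v,\\
U(w_1,w_2v)U(w_2,v)=\omega(w_1,w_2)U(w_1w_2,v).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:corner}
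Let $v\in V$.
\begin{enumerate}
\item The unitaries $U(w,v)$, $w\in W_v$, form a basis of the commutant
$P_v$ of $\sigma_v(A_p)$.
\item The center of $A_p$ is $C(V/W)$, and $\ker\sigma_v$ is the closed
ideal generated by the central elements vanishing at $[v]$. In particular,
every irreducible representation of $A_p$ factors through some $\sigma_y$.
\item On some small ball $B$ about $v$ there is a second choice of $\iota$
for which $U(w,y)=U(w,v)$ for all $w\in W_v$ and $y\in B$. Passing to it
replaces $\sigma_y$ by $\Ad G(y)\circ\sigma_y$, with $G:B\to\SU(l)$
continuous.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $m\in M$ is fixed by $W_v$, multiply it by a radial bump function on
a small ball about $v$ and extend equivariantly. This shows that the image
$A(v)$ of $A$ at $v$ is the commutant of $\{U_w:w\in W_v\}$. These unitaries
therefore span the commutant of $A(v)$, and they are linearly independent by
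\eqref{eq:trace}. As $p(v)$ has central support $1$ in $M_r(A(v))$,
compression by $p(v)$ maps the commutant of $M_r(A(v))$ isomorphically onto
the commutant of the corner.

(2) By (1), a central element is scalar at each free point, hence at every
point. The statement about the kernel follows because $y\mapsto\|a(y)\|$ is
a continuous function on $V/W$ for each $a\in A_p$.

(3) For $y$ near $v$, let $\iota_v(y)$ be the isometry in the polar
decomposition of $p(y)\iota(v)$. Then
$(1\otimes U_w)\iota_v(y)=\iota_v(wy)U(w,v)$ for $w\in W_v$, as required.
For $G(y)$ take $\iota_v(y)^*\iota(y)$, divided by a continuous $l$-th root
of its determinant.
\end{proof}

We end this section with the groups which appear in the Morita
classification. Let $b$ be an $F$-invariant alternating bilinear form on
$V$. Then
\[
\nu_b(w_1,w_2)=\tfrac12 b(\lambda_1,f_1\lambda_2)
\]
is a real $2$-cocycle on $W$. We call $b$ \emph{integral} if
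$b(\Lambda,\Lambda)\subseteq\Z$. In that case there is a function
$\varepsilon:\Lambda\to\{\pm1\}$ with
\begin{equation}\label{eq:semi}
\varepsilon(\lambda+\mu)
=(-1)^{b(\lambda,\mu)}\varepsilon(\lambda)\varepsilon(\mu);
\end{equation}
given a basis $(e_i)$ of $\Lambda$, let $\varepsilon(\sum n_ie_i)$ be $-1$
to the power $\sum_{i<j}n_in_jb(e_i,e_j)$. For $f\in F$ the function
$\lambda\mapsto\varepsilon(\lambda)\varepsilon(f^{-1}\lambda)$ is a
character, so it equals $e(\langle\lambda,t^b_f\rangle)$ for some
$t^b_f\in\frac12N$. We take $t^b_1=0$. The vectors $t^b_f$ satisfy
\eqref{eq:vector}.

\begin{definition}\label{def:b}
For an $F$-invariant integral alternating form $b$, let $\Gamma^b$ be the
crystallographic group with lattice $N$ and point group $F$ defined by the
vectors $t_f+t^b_f$.
\end{definition}

Another choice of $\varepsilon$ conjugates $\Gamma^b$ by a translation. The
groups $\Gamma$ and $\Gamma^b$ have the same $W$, and by \eqref{eq:omega}
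the multiplier of $\Gamma^b$ is
\begin{equation}\label{eq:omegab}
\omega^b(w_1,w_2)
=\omega(w_1,w_2)\,\varepsilon(\lambda_2)\varepsilon(f_1\lambda_2).
\end{equation}
For a function $J:W\times V\to\T$ we write
\[
\partial J(w_1,w_2,v)=J(w_1,w_2v)J(w_2,v)\overline{J(w_1w_2,v)}.
\]
By \eqref{eq:semi}, the coboundary of
$(\lambda,f)\mapsto\varepsilon(\lambda)$ is
$\varepsilon(\lambda_2)\varepsilon(f_1\lambda_2)e(\nu_b(w_1,w_2))$. Also
$e(\nu_b)=\pm1$, and $\partial$ takes the function
$e(\frac12b(\lambda,fv))$ to $e(\nu_b)$. Hence
\begin{equation}\label{eq:classb}
[\omega^b]=[\omega\,e(-\nu_b)]\quad\text{in } H^2(W,\T),
\end{equation}
and
\begin{equation}\label{eq:Jb}
\partial J_b=\omega\,\overline{\omega^b},\quad\text{where}\quad
J_b\bigl((\lambda,f),v\bigr)
=\varepsilon(\lambda)\,e\bigl(\tfrac12b(\lambda,fv)\bigr).
\end{equation}

\section{Isomorphisms and the transport of twisting maps}
\label{sec:3}

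This section is devoted to the following theorem, from which both
classification results will follow.

\begin{thm}\label{thm:transport}
Suppose that $\Gamma$ and $\Gamma'$ are crystallographic groups, that
$p\in M_r(A)$ is a full projection, and that $\Phi:A_p\to A'$ is an
isomorphism. Then there are an isomorphism $\theta:W\to W'$ and a continuous
function $J:W\times V\to\T$ such that
\[
\omega\,\overline{\theta^*\omega'}=\partial J.
\]
If $r=1$ and $p=1$, then $J$ can be taken independent of $v$, so that
$\omega$ and $\theta^*\omega'$ have the same class in $H^2(W,\T)$.
\end{thm}

We fix $\Phi$ for the rest of the section. By Lemma~\ref{lem:corner} its
restriction to the centers is given by a homeomorphism
$\bar\psi:V/W\to V'/W'$. We write $\pi'_{v'}$ also for evaluation of $A'$
at~$v'$.

\begin{lem}\label{lem:fibers}
If $\bar\psi[v]=[v']$, then $\sigma_v$ is unitarily equivalent to
$\pi'_{v'}\circ\Phi$. Moreover, $|W_v|=|W'_{v'}|$, and $\Tr U(w,v)=0$ for
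$w\in W_v\setminus\{1\}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:corner}, the largest dimension of an irreducible
representation is $l$ for $A_p$ and $|F'|$ for $A'$. So $l=|F'|$. If $v$ is
free, the two representations in question are unital $l$-dimensional
representations of $A_p/\ker\sigma_v\cong M_l(\C)$, and are therefore
equivalent. Thus $\Tr\sigma_v(a)=\Tr\pi'_{v'}(\Phi(a))$ for $[v]$ in a dense
subset of $V/W$. By continuity this holds everywhere, which proves the first
assertion.

It follows that $P_v$ is unitarily conjugate to the commutant of
$\pi'_{v'}(A')$. Comparing dimensions gives $|W_v|=|W'_{v'}|$. On the latter
commutant the normalized matrix trace agrees with the normalized trace of
left multiplication, by \eqref{eq:trace}. The same is then true on $P_v$,
where left multiplication by $U(w,v)$ has trace zero for $w\ne1$.
\end{proof}

Let $c(v)$ be the codimension of the affine subspace $\Fix(W_v)$, and put
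$V^\circ=\{v:c(v)\le2\}$. This is the complement of a locally finite union
of affine subspaces of codimension at least three, so it is open, connected
and simply connected. Similarly, if $O\subseteq V$ is open and connected,
then $\{v\in O:c(v)\le1\}$ is connected and dense in $O$. A point
$v\in V^\circ$ which is not free is of one of three types:
\begin{itemize}
\item a \emph{wall point}: $c(v)=1$, and $W_v$ is generated by one
reflection;
\item a \emph{corner point}: $c(v)=2$, and $W_v$ is a dihedral reflection
group of order $2m$ with $m\ge2$;
\item a \emph{rotation point}: $c(v)=2$, and $W_v$ is a cyclic group of
rotations of order $m\ge2$.
\end{itemize}
In the first two cases a small ball $B$ about $v$ contains a \emph{chamber}
$Q$, that is, a relatively closed half ball or wedge which maps
homeomorphically onto $B/W_v$. The wall points of $Q$ form one or two
connected \emph{faces}, and the reflections in the faces are Coxeter
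generators of $W_v$.

\begin{prop}\label{prop:lift}
There are an isomorphism $\theta:W\to W'$ and a $\theta$-equivariant
homeomorphism $\psi:V^\circ\to V'^\circ$ which covers $\bar\psi$.
\end{prop}

\begin{proof}
Near $[v]$, the orbits whose stabilizers have order $|W_v|$ form a manifold
of dimension $n-c(v)$. By Lemma~\ref{lem:fibers} and invariance of domain,
$n=n'$ and $\bar\psi$ preserves $c$. A point with $c=2$ is a corner point
exactly when it is a limit of wall points. So $\bar\psi$ preserves the three
types.

By a \emph{lift} on an open set $O\subseteq V^\circ$ we mean a locally
injective continuous map $O\to V'$ covering $\bar\psi$. We first show that
there is a lift near each $v\in V^\circ$. This is clear if $v$ is free.
Otherwise choose $v'$ with $[v']=\bar\psi[v]$, and small balls $B$ and $B'$
about $v$ and $v'$ with $\bar\psi(B/W_v)\subseteq B'/W'_{v'}$.

If $v$ is a wall or corner point, then $\bar\psi$ gives an open embedding
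$j:Q\to Q'$ of chambers which preserves $c$. Each face of $Q$ is mapped into
a face of $Q'$, and $j(Q)$ meets every face of $Q'$ because it is a
neighborhood of $v'$. So $j$ matches the faces bijectively. The two Coxeter
groups have the same order, and this matching extends to an isomorphism
$\theta_v:W_v\to W'_{v'}$ with $\theta_v(W_x)=W'_{j(x)}$ for $x\in Q$. Then
$wx\mapsto\theta_v(w)j(x)$ is an injective lift on $B$.

If $v$ is a rotation point, let $\dot B$ and $\dot B'$ be the sets of free
points in the two balls. The quotients $\dot B/W_v$ and $\dot B'/W'_{v'}$
have fundamental group $\Z$. The map between these groups induced by
$\bar\psi$ is onto, since $\bar\psi(B/W_v)$ contains the image of a smaller
ball about $v'$. So it is an isomorphism. Hence $\bar\psi$ lifts to a map
$\dot B\to\dot B'$ of the $m$-fold coverings. This map is equivariant for an
isomorphism of the covering groups, and is therefore injective. For
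$x\in B\setminus\dot B$ there is only one point of $B'$ over $\bar\psi[x]$,
and sending $x$ to it extends the map to an injective lift on $B$.

Next, two lifts $\psi_1$ and $\psi_2$ on a connected open set differ by a
unique element of $W'$. At free points we have $\psi_2(y)=w'(y)\psi_1(y)$,
with $w'(y)$ unique and locally constant. Let $x$ be a wall point with
reflection $s$. After translating $\psi_2$, we may suppose that the two
lifts agree near $x$ on one side of the wall, hence also at $x$. Let $s'$ be
the reflection at $\psi_1(x)$. For free $y$ near $x$, the point $\psi_i(sy)$
is $\psi_i(y)$ or $s'\psi_i(y)$, and local injectivity excludes the first.
So the lifts agree on both sides. Thus $w'$ extends to a locally constant
function on the connected dense set where $c\le1$, which proves the claim.

The germs of lifts therefore form a principal $W'$-bundle over the simply
connected space $V^\circ$, and there is a global lift $\psi$. For $w\in W$
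the lift $\psi\circ w$ equals $\theta(w)\circ\psi$ for a unique
$\theta(w)\in W'$, and $\theta$ is a homomorphism. If $\psi'$ is a global
lift of $\bar\psi^{-1}$, then $\psi'\psi$ and $\psi\psi'$ are lifts of
identity maps, so they are given by elements of $W$ and $W'$. Hence $\psi$
is a homeomorphism and $\theta$ is an isomorphism.
\end{proof}

Identify $\ell^2(F')$ with $\C^l$. For $y\in V^\circ$ put
$\sigma'_y=\pi'_{\psi(y)}\circ\Phi$, so that
$\sigma'_{wy}=\Ad U'_{\theta(w)}\circ\sigma'_y$. Let $\cS(y)$ be the set of
unitaries $T$ with $\Ad T\circ\sigma_y=\sigma'_y$. By
Lemma~\ref{lem:fibers} it is a coset of the unitary group of $P_y$. Since
both families of representations are continuous,
\begin{equation}\label{eq:closed}
y_i\to y,\quad T_i\in\cS(y_i),\quad T_i\to T
\qquad\Longrightarrow\qquad T\in\cS(y).
\end{equation}
For free $y$ the set $\cS(y)$ is a single point of the compact group
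$\PU(l)$, and by \eqref{eq:closed} this point depends continuously on $y$.
So the sets $\cS(y)\cap\SU(l)$ form a principal $\mu_l$-bundle over the free
points.

\begin{definition}
An \emph{admissible section} over an open set $O\subseteq V^\circ$ is a
continuous choice of $S(y)\in\cS(y)\cap\SU(l)$, for the free points $y$ of
$O$, with the following property. If $x\in O$ is a wall point with
reflection $s$, then
\begin{equation}\label{eq:wall}
\|S(sy)-S(y)\|\to0\qquad\text{as } y\to x\text{ through free points.}
\end{equation}
\end{definition}

We do not ask that $S(y)$ converge as $y\to x$. Note that \eqref{eq:wall} is
unaffected when $S$ is multiplied, on either side, by a unitary function
which is continuous on all of $O$. So in constructing an admissible section
near a point $v\in V^\circ$, we may work on a small ball $B$ with the choice
of $\iota$ given by Lemma~\ref{lem:corner}(3). Then $W_v$ acts on $M_l(\C)$
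in two ways,
\[
\alpha_w=\Ad U(w,v)\qquad\text{and}\qquad\alpha'_w=\Ad U'_{\theta(w)},
\]
and $\sigma_{wy}=\alpha_w\circ\sigma_y$ and
$\sigma'_{wy}=\alpha'_w\circ\sigma'_y$ on $B$. For a twist $\tau$ on a
finite group $H$, we let
\[
q_\tau=\frac1{|H|}\sum_{h\in H}\tau_h
\]
be the projection onto the fixed vectors. The next lemma identifies the
twists on a stabilizer with certain points of the spectrum, and transports
them by $\Phi$.

\begin{lem}\label{lem:partner}
Let $x\in B$.
\begin{enumerate}
\item There is a bijection $\tau\mapsto\tau'$ from the $\alpha$-twists on
$W_x$ onto the $\alpha'$-twists on $W_x$, determined by
$Tq_\tau T^*=q_{\tau'}$ for all $T\in\cS(x)$. We call $\tau'$ the
\emph{partner} of $\tau$ at $x$.
\item If $\tau'$ is the partner of $\tau$ at $x$, then $\tau'|_{W_y}$ is the
partner of $\tau|_{W_y}$ at $y$ for all $y$ near $x$.
\end{enumerate}
\end{lem}

\begin{proof}
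(1) By Lemma~\ref{lem:corner}(1), $q_\tau$ is a non-zero central projection
of $P_x$ with $P_xq_\tau=\C q_\tau$. Conversely, given such a projection
$q$, each $\alpha_w$ with $w\in W_x$ is implemented by a unique unitary
$\tau_w$ with $\tau_wq=q$. These unitaries form a twist, and $q_\tau=q$. So
twists correspond bijectively to the one-dimensional summands of $P_x$. In
particular, distinct twists have orthogonal projections. The same holds for
$\alpha'$. Conjugation by $T\in\cS(x)$ carries $P_x$ onto the commutant of
$\sigma'_x$, and its effect on the center of $P_x$ does not depend on $T$.

(2) Suppose not. There are only finitely many subgroups and twists, so we
can find $y_i\to x$ with a common stabilizer $H\subseteq W_x$ such that
$\tau|_H$ has the same partner $\kappa\ne\tau'|_H$ at every $y_i$. Choose
$T_i\in\cS(y_i)$. By \eqref{eq:closed} a subsequence converges to some
$T\in\cS(x)$, and then
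\[
q_{\tau'}=Tq_\tau T^*\le Tq_{\tau|_H}T^*=q_\kappa .
\]
But $0\ne q_{\tau'}\le q_{\tau'|_H}$, and $q_{\tau'|_H}$ is orthogonal to
$q_\kappa$.
\end{proof}

\begin{prop}\label{prop:section}
There is an admissible section over $V^\circ$. It is unique up to a constant
factor in $\mu_l$.
\end{prop}

\begin{proof}
The ratio of two admissible sections is a locally constant $\mu_l$-valued
function on the free points. By \eqref{eq:wall} it takes the same value on
the two sides of a wall, so it is constant over any connected open set. If
admissible sections exist locally, their germs therefore form a principal
$\mu_l$-bundle over $V^\circ$, and this bundle is trivial because $V^\circ$
is simply connected. It remains to construct an admissible section over the
ball $B$ above. There is nothing to do if $v$ is free.

\emph{Wall and corner points.} Let $Q$ be a chamber in $B$, and let $s_i$ be
the reflection in its $i$-th face. A twist on $\{1,s_i\}$ is given by a
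self-adjoint unitary $u_i$ implementing $\alpha_{s_i}$, and such a unitary
exists. By Lemma~\ref{lem:partner}(2) its partner $u_i'$ is the same at all
points of the $i$-th face. The associated projections are $(1+u_i)/2$ and
$(1+u_i')/2$, so
\begin{equation}\label{eq:face}
Tu_iT^*=u_i'\qquad\text{for $x$ in the $i$-th face and } T\in\cS(x).
\end{equation}
In particular $\det u_i=\det u_i'$, and $\rho_i(T)=u_i'Tu_i^*$ is an
involution of $\SU(l)$.

We claim that the $u_i$ can be chosen so that $s_i\mapsto\rho_i$ extends to
an action $\rho$ of $W_v$. Only the relation
$(\rho_1\rho_2)^m=\mathrm{id}$ at a corner point needs proof. If there is an
$\alpha$-twist $\tau$ on $W_v$, take $u_i=\tau_{s_i}$. Then
$u_i'=\tau'_{s_i}$ by Lemma~\ref{lem:partner}(2), so
$(u_1u_2)^m=1=(u_1'u_2')^m$. If there is none, then by
Lemma~\ref{lem:partner}(1) there is no $\alpha'$-twist on $W_v$ either. Now
$(u_1u_2)^m$ is a scalar which is conjugate under $u_1$ to its inverse, so
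it is $\pm1$. It cannot be $1$, or $u_1$ and $u_2$ would define a twist. The
same applies to $u_1'$ and $u_2'$, so $(u_1u_2)^m=-1=(u_1'u_2')^m$. In both
cases the relation holds.

The free points of $Q$ form a convex set, so we can choose a continuous
section $S$ there. Extend it to the free points of $B$ by
$S(wy)=\rho_w(S(y))$. This lies in $\cS(wy)$, since $\rho_w$ has the form
$T\mapsto u'Tu^*$ with $\Ad u=\alpha_w$ and $\Ad u'=\alpha'_w$. If $y$ tends
to a point $x$ of the $i$-th face, every cluster point of $S(y)$ lies in
$\cS(x)$, and is fixed by $\rho_i$ because of \eqref{eq:face}. This gives
\eqref{eq:wall} at $x$. Since the maps $\rho_w$ are isometries,
\eqref{eq:wall} holds at every wall point of $B$.

\emph{Rotation points.} There are no wall points in $B$, and the fundamental
group of the set of free points of $B$ is generated by an arbitrarily small
circle about $v$, orthogonal to $\Fix(W_v)$. We have to show that the
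$\mu_l$-bundle has trivial monodromy along such a circle.

Let $g\in W_v$ be a rotation through $2\pi/m$. Choose unitaries $u$ and $u'$
which implement $\alpha_g$ and $\alpha'_g$ and satisfy $u^m=u'^m=1$. By
Lemma~\ref{lem:fibers} and \eqref{eq:trace}, $\Tr u^j=\Tr u'^j=0$ for
$0<j<m$. So every $m$-th root of unity $\zeta$ is an eigenvalue of $u$ and
of $u'$ with multiplicity $d=l/m$. In particular $\det u=\det u'$. The
spectral projections $q_\zeta$ of $u$ span $P_v$; they are the projections
of the $m$ twists on $W_v$. Fix $T_0\in\cS(v)\cap\SU(l)$. By
Lemma~\ref{lem:partner}(1), $T_0q_\zeta T_0^*$ is the spectral projection of
$u'$ for some eigenvalue $\zeta'$, and $\zeta\mapsto\zeta'$ is a permutation
of $\mu_m$.

We know nothing more about this permutation, but it disappears from a
product over all the twists. For any matrix $T$ put
\[
\delta(T)=\prod_{\zeta\in\mu_m}\frac1d\Tr(q_\zeta T_0^*Tq_\zeta).
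\]
Replacing $T$ by $u'Tu^*$ multiplies the factor with index $\zeta$ by
$\zeta'\bar\zeta$. Hence
\begin{equation}\label{eq:delta}
\delta(zu'Tu^*)=z^m\delta(T)\qquad\text{for } z\in\T.
\end{equation}
An element of $\cS(v)$ has the form $T=T_0\sum z_\zeta q_\zeta$, and then
$\delta(T)^d=\prod z_\zeta^d=\det T$. So $\delta$ maps $\cS(v)\cap\SU(l)$
into $\mu_d$.

Parametrize the circle by $\gamma:\R\to B$, at constant speed and with least
period $m$, so that $\gamma(t+1)=g\gamma(t)$. Choose
$T(t)\in\cS(\gamma(t))\cap\SU(l)$ continuous in $t$. Both $T(t+1)$ and
$u'T(t)u^*$ lie in $\cS(\gamma(t+1))\cap\SU(l)$, so there is a constant
$z\in\mu_l$ with
\[
T(t+1)=zu'T(t)u^*.
\]
Thus $T(t+m)=z^mT(t)$, and the monodromy is $z^m\in\mu_d$. Take disjoint
open discs of equal radius about the points of $\mu_d$. If the circle is
small enough, then \eqref{eq:closed} shows that $\delta(T(t))$ lies in their
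union for all $t$, and therefore in just one of them. By \eqref{eq:delta},
$\delta(T(1))=z^m\delta(T(0))$. Hence $z^m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Let $\theta$ be as in Proposition~\ref{prop:lift}, and let $S$ be an
admissible section over $V^\circ$. Fix $w\in W$. Since $V$ is simply
connected, there is a continuous function $J_0:V\to\T$ with
\[
J_0(y)^l=\det U(w,y)\,\overline{\det U'_{\theta(w)}}.
\]
Then
$y\mapsto\overline{J_0(y)}\,(U'_{\theta(w)})^*S(wy)U(w,y)$ is again an
admissible section. By Proposition~\ref{prop:section} it equals $zS$ for a
constant $z\in\mu_l$. With $J(w,y)=zJ_0(y)$ we obtain
\[
S(wy)U(w,y)=J(w,y)\,U'_{\theta(w)}S(y)
\]
for all free $y$. Computing $S(w_1w_2y)U(w_1,w_2y)U(w_2,y)$ in two ways, by
means of this identity and \eqref{eq:cocycle}, gives
\[
\omega(w_1,w_2)J(w_1w_2,y)
=J(w_1,w_2y)J(w_2,y)\,\omega'(\theta(w_1),\theta(w_2)).
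\]
By continuity this holds for all $y\in V$. If $r=1$ and $p=1$, then $U(w,y)$
does not depend on $y$, so $J_0^l$ is constant, and so is $J_0$.
\end{proof}

\section{Main Theorems}
\label{sec:4}

\begin{thm}\label{thm:main}
Suppose that $\Gamma$ is a crystallographic group and that $H$ is a discrete
group. If $C^*(H)$ or $C^*_r(H)$ is isomorphic to $C^*(\Gamma)$, then $H$ is
isomorphic to $\Gamma$.
\end{thm}

\begin{proof}
If $H$ is crystallographic, this follows from Theorem~\ref{thm:transport},
with $r=1$ and $p=1$, and Proposition~\ref{prop:recover}. So it is enough to
see that $H$ is isomorphic to a crystallographic group. This is known
(compare \cite{clmw}), and we include the short argument.

By Lemma~\ref{lem:bloch} the group algebra $\C H$ embeds in an algebra of
matrix functions, so it satisfies a polynomial identity. By the theorem of
Isaacs and Passman \cite[Chapter~5]{pa}, $H$ then has an abelian subgroup of
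finite index. In particular $C^*(H)=C^*_r(H)$. The center of this algebra is
isomorphic to $C(V/W)$, which has no non-trivial projections. So $H$ has no
non-trivial finite normal subgroup. In such a group the elements with finite
conjugacy class form a torsion-free abelian normal subgroup $K$
\cite[Chapter~4]{pa}. In our case $K$ has finite index, and it is therefore
its own centralizer.

Thus the finite group $H/K$ acts faithfully on the compact connected group
$\widehat K$. The Fourier coefficients of a central element of $C^*_r(H)$
are square summable and constant on conjugacy classes, so they are supported
in $K$. Hence the center is $C(\widehat K)^{H/K}$, and the orbit space of
$\widehat K$ is homeomorphic to $V/W$. Proper closed subgroups of
$\widehat K$ are nowhere dense, so some point of $\widehat K$ has trivial
stabilizer. A neighborhood of it is homeomorphic to an open subset of $V/W$,
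and $V/W$ contains a dense open $n$-manifold. So $\widehat K$ is locally
Euclidean, hence a torus, and $K\cong\Z^n$. By Zassenhaus' theorem, a group
with a self-centralizing normal subgroup $\Z^n$ of finite index is
isomorphic to a crystallographic group \cite{ch}.
\end{proof}

\begin{cor}\label{cor:flat}
Two closed connected flat Riemannian manifolds are affinely diffeomorphic if
and only if their fundamental groups have isomorphic $C^*$-algebras.
\end{cor}

\begin{proof}
If the algebras are isomorphic, then Theorem~\ref{thm:transport} and
Proposition~\ref{prop:recover} give an affine conjugacy of the two groups of
covering transformations. The converse is clear.
\end{proof}

For separable $C^*$-algebras, Morita equivalence is the same as stable
isomorphism \cite{bgr}. The next theorem says exactly how much of $\Gamma$
is lost by stabilizing.

\begin{thm}\label{thm:morita}
Suppose that $\Gamma$ and $\Gamma'$ are crystallographic groups. Then
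$C^*(\Gamma)$ and $C^*(\Gamma')$ are Morita equivalent if and only if
$\Gamma'\cong\Gamma^b$ for some $F$-invariant integral alternating form $b$.
\end{thm}

\begin{proof}[Proof of necessity]
Since $A$ and $A'$ are unital and Morita equivalent, $A'\cong A_p$ for a
full projection $p$ in some $M_r(A)$ \cite[\S2]{ri}. Take $\theta$ and $J$
from Theorem~\ref{thm:transport}, and write $J=e(j)$ with
$j:W\times V\to\R$ continuous. Since $\partial J$ does not depend on $v$,
neither does
\[
\nu(w_1,w_2)=j(w_1,w_2v)+j(w_2,v)-j(w_1w_2,v).
\]
So $\nu$ is a real $2$-cocycle on $W$, and
$\theta^*\omega'=\omega\,e(-\nu)$.

The formula $b(\lambda,\mu)=\nu(\lambda,\mu)-\nu(\mu,\lambda)$ defines an
$F$-invariant alternating form on $\Lambda$, which we extend to $V$. Both
$\omega$ and $\theta^*\omega'$ are identically $1$ on
$\Lambda\times\Lambda$, so $b$ is integral. A class in $H^2(\Lambda,\R)$ is
determined by its alternating form, and restriction from $H^2(W,\R)$ to
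$H^2(\Lambda,\R)$ is injective because $\Lambda$ has finite index. Hence
$\nu$ is cohomologous to $\nu_b$. By \eqref{eq:classb}, $\theta^*\omega'$ is
cohomologous to $\omega^b$, and Proposition~\ref{prop:recover} gives
$\Gamma'\cong\Gamma^b$.
\end{proof}

\begin{proof}[Proof of sufficiency]
Let $U^b$ and $A^b$ be the projective representation and the algebra
belonging to $\Gamma^b$. By \eqref{eq:Jb},
\[
w\cdot(v,m)=\bigl(wv,\;J_b(w,v)\,U^b_w\,m\,U_w^*\bigr)
\]
is an action of $W$ on the trivial bundle $V\times M$. Its continuous
invariant sections form a Hilbert $A^b$--$A$-bimodule, with pointwise
operations and inner products $xy^*$ and $x^*y$. For $v\in V$, the maps
$w\mapsto J_b(w,v)U^b_w$ and $w\mapsto U_w$ are projective representations
of $W_v$ with the same multiplier. By \eqref{eq:trace} they have the same
character, so they have a unitary intertwiner. Using a radial bump function,
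we extend it to an invariant section $x$ with $x(v)$ unitary. Every
irreducible representation of $A$ or $A^b$ factors through evaluation at
some $v$, so both inner products are full.
\end{proof}

\begin{cor}\label{cor:low}
Suppose that $\Gamma$ is a crystallographic group which has dimension at
most three or has cyclic point group. If $\Gamma'$ is crystallographic and
$C^*(\Gamma')$ is Morita equivalent to $C^*(\Gamma)$, then
$\Gamma'\cong\Gamma$.
\end{cor}

\begin{proof}
It suffices to find, for each $b\ne0$, an $F$-invariant solution of
\eqref{eq:semi} with values $\pm1$, for then we may take $t^b_f=0$. If
$n=2$, the invariance of $b$ gives $F\subseteq\operatorname{SO}(2)$. If
$n=3$, it shows that the maps $(\det f)f$ are rotations about a common axis.
So in all cases $F$ acts on $\Lambda/2\Lambda$ through a cyclic group,
generated by $f$ say. We now follow an argument of Atiyah \cite[\S5]{at}.
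The function $\varepsilon$ is $2\Lambda$-periodic, so
$\lambda\mapsto\varepsilon(\lambda)\varepsilon(f\lambda)$ is a character of
$\Lambda/2\Lambda$ which is trivial on the fixed vectors of $f$. It
therefore equals $\chi(\lambda-f\lambda)$ for some character $\chi$ of
$\Lambda/2\Lambda$, and $\varepsilon\chi$ is invariant.
\end{proof}

The bound on the dimension cannot be improved.

\begin{ex}\label{ex:four}
Identify $\R^4$ with the quaternions, and let $\Lambda$ be the Hurwitz
order, spanned by $\qi$, $\qj$, $\qk$ and $\varpi=(1+\qi+\qj+\qk)/2$. Let
$F=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$ act by left multiplication, let $N$ be the
lattice dual to $\Lambda$, and put $\Gamma=N\rtimes F$. The form
\[
b(x,y)=\operatorname{Re}\bigl(\bar xy(\qi+\qj)\bigr)
\]
is alternating, $F$-invariant and integral. We claim that
$\Gamma^b\not\cong\Gamma$.

Otherwise $\Gamma^b$ has a subgroup of order $8$. This subgroup maps onto
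$F$ and fixes a point $x\in E$, so $t^b_f+fx\equiv x\pmod N$ for all $f$.
Then $\eta(\lambda)=\varepsilon(\lambda)e(\langle\lambda,x\rangle)$ is an
$F$-invariant $\T$-valued solution of \eqref{eq:semi}. Invariance under $-1$
gives $\eta^2=1$. Now $\varpi+\qi\varpi=\qi+\qk$ and
$\bar\varpi\qi\varpi=\qk$, so that $b(\varpi,\qi\varpi)=0$, while
$b(\qi,\qk)=-1$. Hence
\[
1=\eta(\varpi)\eta(\qi\varpi)=\eta(\qi+\qk)=-\eta(\qi)\eta(\qk)=-1,
\]
which is absurd. By Theorems~\ref{thm:main} and~\ref{thm:morita},
$C^*(\Gamma)$ and $C^*(\Gamma^b)$ are stably isomorphic but not isomorphic.
\end{ex}

\begin{ex}\label{ex:six}
The same can happen without torsion. Let $K$ be the fundamental group of the
Klein bottle, generated by the isometries $g_1(x,y)=(x+1,y)$ and
$g_2(x,y)=(-x,y+1)$ of $\R^2$, with defining relation
$g_2g_1g_2^{-1}=g_1^{-1}$. In the notation of Example~\ref{ex:four},
$g_1\mapsto\qi$ and $g_2\mapsto\qj$ define a surjection $K\to F$, whose
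kernel $N_0$ consists of translations. The fiber products
\[
\Delta=K\times_F\Gamma\qquad\text{and}\qquad\Delta'=K\times_F\Gamma^b
\]
are crystallographic groups on $\R^2\times\R^4$, with lattice $N_0\times N$
and point group isomorphic to $F$. Both are extensions of $K$ by $N$, hence
torsion-free. If we pull $b$ and $\varepsilon$ back from the second factor,
then $\Delta'=\Delta^b$.

In each group, $N_0$ is the set of translations fixed by the unique element
of order two in the point group. So an isomorphism $\Delta\to\Delta'$ would
induce an isomorphism of $\Delta/N_0\cong\Gamma$ onto
$\Delta'/N_0\cong\Gamma^b$, and there is none. Thus $\Delta$ and $\Delta'$
are non-isomorphic Bieberbach groups of dimension six whose $C^*$-algebras
are stably isomorphic.
\end{ex}

Finite generation of $\Gamma$ was used throughout Section~\ref{sec:3},
through the local structure of the orbifold $V/W$. Our arguments do not
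decide whether infinitely generated torsion-free virtually abelian groups
are $C^*$-superrigid.

\end{document}
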